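\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{The trace conjecture for amenable extensions\\ and for cocompact lattices in Lie groups}
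\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The trace conjecture predicts that the canonical trace maps $K_0(C^*_rG)$ into the subring of $\Q$ generated by the inverses of the orders of the finite subgroups of $G$. It is now known to fail for certain extensions with amenable kernel.

We prove that it holds for every residually finite extension with amenable kernel whose quotient has a $\gamma$-element and satisfies the Baum--Connes conjecture \emph{without coefficients}. There is a corresponding statement for groups acting on trees.

As a consequence we obtain the trace conjecture, and in the torsion-free case the Kadison--Kaplansky conjecture, for all cocompact lattices in linear Lie groups with finitely many components. No restriction is placed on the radical or on the rank. We also obtain it for all linear groups over global fields whose semisimple quotient contains no nontrivial unipotent element. In general these groups do not have the rapid decay property.
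\end{abstract}

\section{Introduction}

Throughout, discrete groups are countable. For such a group $G$ consider the Baum--Connes assembly map and the homomorphism induced by the canonical trace,
\[
 K_0^G(\underline EG)\xrightarrow{\ \mu_G\ }K_0(C^*_rG)\xrightarrow{\ \tr_G\ }\R .
\]
Let $\Lambda^G\subset\Q$ be the subring generated by the numbers $1/\abs F$, where $F$ runs through the finite subgroups of $G$. Extending Atiyah's $L^2$-index theorem, L\"uck \cite[Theorem 0.3]{Lueck} proved
\begin{equation}\label{eq:lueck}
 \tr_G(\im\mu_G)\subset\Lambda^G .
\end{equation}
By the \emph{trace conjecture} for $G$ we mean the assertion that $\tr_G(K_0(C^*_rG))\subset\Lambda^G$. If $G$ is torsion-free then $\Lambda^G=\Z$. Since the trace is faithful, the conjecture then implies the Kadison--Kaplansky conjecture: $0$ and $1$ are the only projections in $C^*_rG$.

Both conjectures are false in general \cite{OAIirr,OAIkk}, and every number in $(0,1)$ occurs as the trace of a projection \cite{Yu}. The groups of \cite{OAIirr} are extensions of a group $Q$ by an abelian group, and $Q$ can be chosen to satisfy the Baum--Connes conjecture \cite{AFS}. One therefore wants to know when an amenable normal subgroup can be ignored.

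The usual permanence theorem for extensions \cite{CEO} requires the Baum--Connes conjecture \emph{with coefficients} for the quotient. For lattices in simple Lie groups of higher rank this is a long-standing problem, and strong property (T) obstructs the standard methods \cite{LafT}. We show that, as far as the trace is concerned, residual finiteness can take the place of the coefficients.

\begin{definition}\label{def:formula}
A \emph{$\gamma$-element} for a group $Q$ is a class $\gamma\in KK^Q(\C,\C)$ which factors through a proper $Q$-$C^*$-algebra and whose pull-back to $\underline EQ$ is $1$. By descent it acts on $K_0(C^*_rQ)$, as an idempotent with image $\im\mu_Q$. We say that $Q$ satisfies the \emph{trace formula} if it has a $\gamma$-element and
\[
 \tr_Q(\gamma\cdot y)=\tr_Q(y)\qquad\text{for all }y\in K_0(C^*_rQ).
\]
\end{definition}

A $\gamma$-element exists for every group which embeds coarsely into Hilbert space \cite{Tu05}. If it exists and $\mu_Q$ is surjective, the trace formula holds.

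In \cite{Schick}, a group acting on a tree is called subdued by $Q$ if it has a homomorphism to $Q$ which is injective on the vertex stabilizers. It is shown there that its range of traces is then contained in that of $Q$. We relax the injectivity.

\begin{definition}
A homomorphism $\alpha\colon G\to Q$ \emph{subdues $G$ amenably} if $G$ acts on a tree in such a way that $\ker\alpha\cap G_v$ is amenable for every vertex stabilizer $G_v$.
\end{definition}

The tree may be a point, so every homomorphism with amenable kernel qualifies.

\begin{theorem}\label{thm:main}
Let $\alpha\colon G\to Q$ subdue $G$ amenably, and let $Q$ satisfy the trace formula. Suppose that every nontrivial element of $\ker\alpha$ has nontrivial image in some amenable quotient of $G$. (This holds, for instance, if $G$ is residually finite.) Then
\[
 \tr_G\bigl(K_0(C^*_rG)\bigr)=\tr_G(\im\mu_G)\subset\Lambda^G .
\]
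\end{theorem}

The theorem applies to the following groups.

\begin{theorem}\label{thm:appl}
The trace conjecture holds for $G$ in each of the following cases.
\begin{enumerate}
\item\label{it:lattice} $G$ is a cocompact lattice in a linear Lie group with finitely many components.
\item\label{it:linear} $G\subset GL_n(\overline K)$, where $\overline K$ is the algebraic closure of a global field, and the image of $G$ in $\mathbf G/\mathbf R$ contains no nontrivial unipotent element. Here $\mathbf G$ is the Zariski closure of $G$ and $\mathbf R$ is its solvable radical.
\item\label{it:semidirect} $G=N\rtimes Q$, where $N$ is finitely generated, residually finite and amenable, $Q$ satisfies the trace formula, and the action is arbitrary.
\end{enumerate}
If in addition $G$ is torsion-free, then $\tr_G(K_0(C^*_rG))=\Z$ and $C^*_rG$ has no nontrivial projections.
\end{theorem}

\begin{example}\label{ex}
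\begin{enumerate}
\item\label{ex:affine} Let $D$ be a central division algebra of degree $d\ge3$ over $\Q$ which splits over $\R$. Let $\mathcal O\subset D$ be an order, and let $Q$ be a torsion-free subgroup of finite index in the group of its elements of reduced norm one. Then $G=\mathcal O\rtimes Q$ is a torsion-free cocompact lattice in $\R^{d^2}\rtimes SL_d(\R)$. It is the fundamental group of a torus bundle over a closed locally symmetric space of rank $d-1$. By Theorem \ref{thm:appl}, $C^*_rG$ has no nontrivial projections.
\item Let $Q$ satisfy the trace formula and act on two groups $N_1,N_2$ as in Theorem \ref{thm:appl}(\ref{it:semidirect}). Put
\[
 G=(N_1\rtimes Q)*_Q(N_2\rtimes Q)=(N_1*N_2)\rtimes Q .
\]
The projection to $Q$ subdues $G$ amenably, by means of the Bass--Serre tree. Its kernel is finitely generated and residually finite, so Theorem \ref{thm:main} applies (see the proof of Theorem \ref{thm:appl}(\ref{it:semidirect})).
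\end{enumerate}
\end{example}

\begin{remark}
The Baum--Connes conjecture holds with coefficients for a-T-menable groups \cite{HK} and for hyperbolic groups \cite{LafHyp}. For extensions of such groups by amenable groups, the trace conjecture therefore follows from \cite{CEO}. Lafforgue \cite{Laf02} proved the conjecture without coefficients for cocompact lattices in $SL_3$ over a local field, using the rapid decay property \cite{RRS,LafRD}; see also \cite{Chatterji}.

Neither approach reaches Example \ref{ex}(\ref{ex:affine}), even for $d=3$. The first needs coefficients for $Q$. The second needs rapid decay for $G$, which fails because $G$ contains solvable subgroups of exponential growth \cite{Jolissaint}.
\end{remark}

\begin{remark}
The hypotheses of Theorem \ref{thm:main} cannot be reduced to amenability of the kernel and the Baum--Connes conjecture for the quotient. This is shown by the examples of \cite{OAIirr,AFS} mentioned above.
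\end{remark}

Several ingredients of the proof are borrowed. We approximate the canonical trace through quotients, as in L\"uck's approximation theorem \cite{LueckApprox}. We lift $K$-theory classes by Cuntz's method \cite{Cuntz}, using the Fredholm module of Julg and Valette \cite{JV} which also underlies \cite{Schick}. The new observation is that the approximation should be applied only to the difference between a class and its $\gamma$-part. On this difference every approximating trace vanishes exactly.

\section{The trace conjecture for amenably subdued groups}

This section contains the proofs of Theorems \ref{thm:main} and \ref{thm:appl}. The quotients needed for Theorem \ref{thm:appl} are supplied by the next proposition, which we prove at the end of the section.

\begin{proposition}\label{prop:quotient}
Let $X$ be a finite product of symmetric spaces of noncompact type and of Bruhat--Tits buildings of groups $SL_m$ over local fields. Let $Q$ act isometrically on $X$ with
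\begin{equation}\label{eq:uniform}
 \sup_{x\in X}\abs{\{g\in Q\mid d(gx,x)\le1\}}<\infty .
\end{equation}
Then $Q$ satisfies the trace formula.
\end{proposition}

We begin by deducing Theorem \ref{thm:appl}.

\begin{proof}[Proof of Theorem \ref{thm:appl}]
In all three cases we apply Theorem \ref{thm:main} with a tree consisting of one point.

(\ref{it:lattice}) Let $L$ be the Lie group and $A$ its largest closed amenable normal subgroup. Then $L/A$ acts properly and transitively on a symmetric space $X$ of noncompact type, possibly a point. By Auslander's theorem and the Borel density theorem, the image $Q$ of $G$ in $L/A$ is discrete (see \cite[Chapter VIII]{Raghunathan}). Thus $Q$ acts properly and cocompactly on $X$, which gives \eqref{eq:uniform}. The kernel $G\cap A$ is amenable. Finally $G$ is finitely generated and linear, hence residually finite by Malcev's theorem.

(\ref{it:linear}) Embed $\mathbf G/\mathbf R$ as a closed subgroup in some $SL_m$. Every class in $K_0(C^*_rG)$ comes from a finitely generated subgroup $G_0$, and $\Lambda^{G_0}\subset\Lambda^G$. So it suffices to treat $G_0$, which is residually finite. Let $Q$ be its image in $SL_m(\overline K)$. The kernel of $G_0\to Q$ is solvable.

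Since $Q$ is finitely generated, it lies in $SL_m(\mathcal O_S)$, where $\mathcal O_S$ is the ring of $S$-integers of a global field $K'$. Here $S$ is a finite nonempty set of places containing the archimedean ones. The group $L=\prod_{v\in S}SL_m(K'_v)$ acts properly and cocompactly on the corresponding product $X$ of symmetric spaces and buildings.

The ring $\mathcal O_S$ is discrete in $\prod_{v\in S}K'_v$. Hence there is a neighborhood $U$ of $1$ in $L$ with the following property: if $g\in Q$ has a conjugate in $U$, then its characteristic polynomial is $(t-1)^m$. Such a $g$ is unipotent, and therefore trivial.

By cocompactness there is a compact set $\Omega\subset L$ such that, for each $x\in X$, some $y\in L$ conjugates $\{g\in Q\mid d(gx,x)\le 1\}$ into $\Omega$. Distinct elements $a,b$ of the conjugated set satisfy $a^{-1}b\notin U$. So the size of this set is bounded in terms of $\Omega$ and $U$ alone. This is \eqref{eq:uniform}.

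(\ref{it:semidirect}) A finitely generated residually finite group $N$ has characteristic subgroups $N_i$ of finite index with trivial intersection. The homomorphisms from $N\rtimes Q$ to the finite groups $(N/N_i)\rtimes\Aut(N/N_i)$ then separate the elements of $N$.
\end{proof}

We turn to Theorem \ref{thm:main}, and keep its notation and hypotheses. After passing to an invariant subtree and subdividing, we may assume that the tree is countable and that $G$ acts without inversions. Subdividing only introduces stabilizers which contain an edge stabilizer with index at most two, so the hypothesis is preserved.

The approximating traces will in general not be continuous on $C^*_rG$. We therefore work in a larger completion.

\begin{definition}
Let $\cC$ be the closure of the image of $\C G$ in the minimal tensor product $C^*G\otimes C^*_rQ$ under $g\mapsto g\otimes\alpha(g)$. Here $C^*G$ is the full group $C^*$-algebra. We write $u_g\in\cC$ for the image of $g$.
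\end{definition}

For every unitary representation $\pi$ of $G$, the representation $\pi\otimes(\lambda_Q\circ\alpha)$ extends to $\cC$. It is faithful if $\pi$ is faithful on $C^*G$. Taking $\pi=\lambda_G$ and using Fell's absorption principle, we obtain a homomorphism
\[
 q\colon\cC\to C^*_rG,\qquad u_g\mapsto g .
\]
Similarly, a homomorphism $\beta\colon G\to H$ gives
\[
 \rho_\beta\colon\cC\to C^*_rH\otimes C^*_rQ,\qquad u_g\mapsto\beta(g)\otimes\alpha(g).
\]

\begin{lemma}\label{lem:lift}
The map $q_*\colon K_0(\cC)\to K_0(C^*_rG)$ is surjective.
\end{lemma}

\begin{proof}
Let $V$ and $E$ be the sets of vertices and edges of the tree, and let $\sigma$ be the permutation representation on $\cH=\ell^2V\oplus\ell^2E$. Julg and Valette \cite{JV} construct an operator $F$ such that $(\cH,\sigma,F)$ is a Fredholm module representing $1\in KK^G(\C,\C)$.

Let $G$ act on the Hilbert $\cC$-module $\cH\otimes\cC$ by $\sigma(g)\otimes u_g$. We claim that this action extends to $C^*_rG$. It suffices to show that $\sigma\otimes\pi\otimes(\lambda_Q\circ\alpha)$ is weakly contained in $\lambda_G$ for every $\pi$.

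Now $\sigma$ is a sum of representations $\ell^2(G/S)$, where $S$ is a vertex or edge stabilizer. Put $N_S=S\cap\ker\alpha$. The restriction of $\lambda_Q\circ\alpha$ to $S$ is a multiple of $\ell^2(S/N_S)$. By induction in stages,
\[
 \ell^2(G/S)\otimes\pi\otimes(\lambda_Q\circ\alpha)
 \quad\text{is a multiple of}\quad \Ind_{N_S}^G(\pi|_{N_S}).
\]
As $N_S$ is amenable, $\pi|_{N_S}$ is weakly contained in $\lambda_{N_S}$. Induction preserves weak containment, so the claim follows.

The commutator of $F\otimes1$ with $\sigma(g)\otimes u_g$ is $[F,\sigma(g)]\otimes u_g$, which is compact. Hence $(\cH\otimes\cC,F\otimes1)$ defines a class in $KK(C^*_rG,\cC)$. Its push-forward along $q$ is the reduced descent of $(\cH,\sigma,F)$, which is the identity. So this class gives a right inverse of $q_*$.
\end{proof}

Let $\gamma$ be the $\gamma$-element of $Q$. Its pull-back $\alpha^*\gamma\in KK^G(\C,\C)$ acts by descent on $K_0(C^*_rG)$. For any group $H$ we write $1\otimes\gamma$ for the action on $K_0(C^*_rH\otimes C^*_rQ)$ through the second factor.

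\begin{lemma}\label{lem:compatible}
There is an endomorphism $\widetilde\gamma$ of $K_0(\cC)$ such that, for all $z\in K_0(\cC)$ and all homomorphisms $\beta\colon G\to H$,
\[
 q_*(\widetilde\gamma z)=\alpha^*\gamma\cdot q_*(z),\qquad
 (\rho_\beta)_*(\widetilde\gamma z)=(1\otimes\gamma)\cdot(\rho_\beta)_*(z).
\]
\end{lemma}

\begin{proof}
Represent $\gamma$ by a Fredholm module $(\cH,\sigma,F)$ over $Q$. Let $G$ act on $\cH\otimes\cC$ by $\sigma(\alpha(g))\otimes u_g$. In a faithful representation of $\cC$ this action becomes
\[
 \bigl((\sigma\circ\alpha)\otimes\pi\bigr)\otimes(\lambda_Q\circ\alpha),
\]
so it extends to $\cC$. Together with $F\otimes1$ we obtain a class in $KK(\cC,\cC)$. Let $\widetilde\gamma$ be the map it induces on $K_0(\cC)$.

The push-forward of this cycle along $q$ is $\cH\otimes C^*_rG$, with $u_g$ acting by $\sigma(\alpha(g))\otimes g$. This is also the pull-back along $q$ of the reduced descent of $\alpha^*\gamma$.

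The push-forward along $\rho_\beta$ is $\cH\otimes C^*_rH\otimes C^*_rQ$, with $u_g$ acting by $\sigma(\alpha(g))\otimes\beta(g)\otimes\alpha(g)$. This is also the pull-back along $\rho_\beta$ of the cycle defining $1\otimes\gamma$. In both cases the operator is $F\otimes1$, and the two identities follow.
\end{proof}

The next lemma is the only place where the trace formula for $Q$ is used.

\begin{lemma}\label{lem:product}
Let $H$ be amenable, and let $\tau=\tr_H\otimes\tr_Q$. Then
\[
 \tau((1\otimes\gamma)\cdot w)=\tau(w)\qquad\text{for all }w\in K_0(C^*_rH\otimes C^*_rQ).
\]
\end{lemma}

\begin{proof}
By Tu's theorem \cite{Tu99}, the nuclear algebra $C^*_rH$ is $KK$-equivalent to a commutative one. So the K\"unneth formula holds for it \cite{Schochet}. Consequently a nonzero multiple of $w$ is a sum of external products $a\times b$, with $a\in K_i(C^*_rH)$, $b\in K_i(C^*_rQ)$ and $i\in\{0,1\}$. It suffices to treat one such product. We have $(1\otimes\gamma)\cdot(a\times b)=a\times(\gamma\cdot b)$.

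For $i=0$ the trace formula gives
\[
 \tau(a\times\gamma\cdot b)=\tr_H(a)\tr_Q(\gamma\cdot b)=\tr_H(a)\tr_Q(b)=\tau(a\times b).
\]

For $i=1$ both sides vanish. Indeed, a product of two odd classes is the image of a class of rank zero in $K_0(C(S^1\times S^1))$ under a homomorphism to a matrix algebra over $C^*_rH\otimes C^*_rQ$. The trace pulls back to a finite measure on the torus, and such a measure vanishes on classes of rank zero.
\end{proof}

\begin{lemma}\label{lem:assembly}
For every $x\in K_0(C^*_rG)$, the class $\alpha^*\gamma\cdot x$ lies in $\im\mu_G$.
\end{lemma}

\begin{proof}
The element $\gamma$ factors through a proper $Q$-algebra $P$. Regard $P$ as a $G$-algebra by means of $\alpha$. Assembly is natural for equivariant $KK$-morphisms. It therefore suffices to show that $G$ satisfies the Baum--Connes conjecture with coefficients in $P$.

Put $N=\ker\alpha$. We use the extension theorem of \cite{CEO}, which reads as follows. Suppose that the preimage in $G$ of every finite subgroup of $G/N$ satisfies the conjecture with coefficients in $P$. Then $G$ satisfies it for $P$ if and only if $G/N$ satisfies it for the twisted $G/N$-algebra $P\rtimes_rN$.

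The preimage of a finite subgroup acts on the tree with amenable stabilizers. It satisfies the conjecture with all coefficients, because amenable groups do \cite{HK} and because this property passes from the stabilizers to a group acting on a tree \cite{Oyono}. The algebra $P\rtimes_rN$ is proper for $G/N=\alpha(G)$, and the conjecture holds for proper coefficient algebras \cite{KS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Finite products of amenable groups are amenable. Hence there are homomorphisms $\beta_i\colon G\to H_i$ to amenable groups such that each nontrivial $g\in\ker\alpha$ satisfies $\beta_i(g)\ne1$ for all large $i$. Consider the tracial states
\[
 \tau_i=(\tr_{H_i}\otimes\tr_Q)\circ\rho_{\beta_i}\colon\cC\to\C .
\]
We have $\tau_i(u_g)=1$ if $\alpha(g)=1$ and $\beta_i(g)=1$, and $\tau_i(u_g)=0$ otherwise. So $\tau_i(u_g)\to\tr_G(g)$ for each $g$. All the $\tau_i$ have norm one, hence $\tau_i\to\tr_G\circ q$ pointwise on $\cC$, and therefore also on $K_0(\cC)$.

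Let $x\in K_0(C^*_rG)$. By Lemma \ref{lem:lift} we can write $x=q_*(z)$. Lemmas \ref{lem:compatible} and \ref{lem:product} give
\[
 \tau_i(z-\widetilde\gamma z)=0\qquad\text{for every }i .
\]
The class $z-\widetilde\gamma z$ does not depend on $i$. Passing to the limit and using Lemma \ref{lem:compatible} once more, we obtain
\[
 \tr_G(x)=\tr_G(\alpha^*\gamma\cdot x).
\]
Lemma \ref{lem:assembly} and \eqref{eq:lueck} complete the proof.
\end{proof}

It remains to prove Proposition \ref{prop:quotient}. We use three properties of $X$.

\begin{enumerate}
\item[(a)] $X$ is a proper CAT(0) space with cocompact isometry group. So the number of balls of radius $1/2$ needed to cover a ball of radius $r$ grows at most exponentially in $r$. Together with \eqref{eq:uniform}, this gives constants $C,h\ge1$ such that each ball of radius $r$ is covered by $Ce^{hr}$ unit balls, and
\begin{equation}\label{eq:count}
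 \abs{\{g\in Q\mid d(gx,y)\le r\}}\le Ce^{hr}\qquad\text{for all }x,y\in X .
\end{equation}
\item[(b)] A finite set $Y\subset X$ has a unique circumcenter $c$. If its circumradius is $\varrho$, then
\begin{equation}\label{eq:center}
 \varrho^2+d(z,c)^2\le\max_{y\in Y}d(z,y)^2\qquad\text{for all }z\in X .
\end{equation}
This follows from the CAT(0) inequality, applied along the geodesic from $c$ to $z$.
\item[(c)] $X$ has finite Nagata dimension \cite{LS}. That is, there are $n$ and $c_0$ such that, for each $s>0$, the space $X$ is covered by $n+1$ families of sets of diameter at most $c_0s$, where distinct members of one family have distance greater than $s$.
\end{enumerate}

Fix $o\in X$ and put $\ell(g)=d(o,go)$. We need only the following subexponential form of rapid decay. The first step of its proof is the operator norm localization of \cite{CTWY}.

\begin{lemma}\label{lem:decay}
For each $\varepsilon>0$ there is a constant $C_\varepsilon$ such that every $f\in\C Q$ supported in $\{\ell\le k\}$, where $k\ge1$, satisfies
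\[
 \norm{\lambda_Q(\abs f)}\le C_\varepsilon e^{\varepsilon k}\norm f_2 .
\]
Here $\abs f$ is the pointwise absolute value.
\end{lemma}

\begin{proof}
We may assume that $f\ge0$ and $f(g)=f(g^{-1})$. By \eqref{eq:count} we may also assume that $k$ is large in terms of $\varepsilon$. It suffices to prove the bound with $2\varepsilon$ in the exponent.

Let $T$ be the self-adjoint operator on $\ell^2Q$ with matrix $T(x,y)=f(x^{-1}y)$. Its norm is $\norm{\lambda_Q(f)}$. For $B\subset Q$ let $T_B$ be its compression to $\ell^2B$. Put
\[
 B(z,r)=\{x\in Q\mid d(xo,z)\le r\},\qquad M(r)=\sup_{z\in X}\norm{T_{B(z,r)}} .
\]

Apply (c) with $s=2k$. This partitions $Q$ into $n+1$ sets $U_0,\dots,U_n$, according to the family which covers $xo$. The $k$-neighborhoods of the members of one family are disjoint, and $T(x,y)=0$ when $d(xo,yo)>k$. So each operator $T1_{U_i}$ is block diagonal, and
\begin{equation}\label{eq:onl}
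 \norm T\le(n+1)M(ak),\qquad\text{where }a=2c_0+1 .
\end{equation}

\emph{Choice of a radius.} Choose an integer $m$ so large that $\delta=a/m$ satisfies $2h\sqrt{a\delta}\le\varepsilon$. Put $r_j=(a-j\delta)k$ for $0\le j\le m$.

Starting with $j=m$ and working downwards, choose numbers $\theta_j>0$ and even integers $L_j\ge2$ such that
\[
 \theta_1+\dots+\theta_m\le\varepsilon,\qquad
 L_j\theta_j\ge2ha+1,\qquad
 L_j(\theta_1+\dots+\theta_{j-1})\le\varepsilon .
\]
These choices do not depend on $k$ or $f$.

Suppose that $M(r_j)\ge e^{-\theta_jk}M(r_{j-1})$ for all $j=1,\dots,m$. Then \eqref{eq:onl} and \eqref{eq:count} give
\[
 \norm T\le(n+1)e^{\varepsilon k}M(0)\le(n+1)Ce^{\varepsilon k}\norm f_\infty ,
\]
and we are done. Otherwise take the first $j$ for which this inequality fails, and put $r=r_{j-1}$ and $L=L_j$. Then
\begin{align}
 M(r)^L&\ge(n+1)^{-L}e^{-\varepsilon k}\norm T^L,\label{eq:large}\\
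 M(r_j)^L&\le e^{-(2ha+1)k}M(r)^L.\label{eq:drop}
\end{align}
Choose $z$ such that $B=B(z,r)$ satisfies $\norm{T_B}\ge M(r)/2$.

\emph{Counting cycles.} A \emph{cycle} is a tuple $(x_i)_{i\in\Z/L}$ in $Q$. Its weight is $\prod_iT(x_i,x_{i+1})\ge0$. Its center and radius are the circumcenter and circumradius of $\{x_io\mid i\in\Z/L\}$. As $L$ is even, the total weight of the cycles in $B$ is
\[
 \Tr(T_B^L)\ge(M(r)/2)^L .
\]

Consider first the cycles in $B$ of radius at most $r_j-1$. By \eqref{eq:center} their centers lie within distance $r$ of $z$. So each of them is contained in one of at most $Ce^{hr}$ sets of the form $B\cap B(z',r_j)$. By \eqref{eq:count} and \eqref{eq:drop}, their total weight is at most
\[
 Ce^{hr}\,\abs B\,M(r_j)^L\le C^2e^{-k}M(r)^L .
\]
For large $k$ this is at most $\frac12(M(r)/2)^L$.

Every other cycle in $B$ has radius greater than $r-\delta k-1$. By \eqref{eq:center} its center $c$ satisfies
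\[
 d(z,c)^2\le2r(\delta k+1)\le4a\delta k^2 ,
\]
provided that $k\ge1/\delta$. Each cycle is a left translate of a unique cycle with $x_0=1$, which has the same weight and radius, and centers are equivariant. By \eqref{eq:count}, a given cycle with $x_0=1$ has at most
\[
 Ce^{2h\sqrt{a\delta}\,k}\le Ce^{\varepsilon k}
\]
translates of this second kind. The total weight of all cycles with $x_0=1$ is
\[
 \langle T^L\delta_1,\delta_1\rangle=\langle T^{L-2}T\delta_1,T\delta_1\rangle\le\norm T^{L-2}\norm f_2^2 .
\]

We conclude that
\[
 \tfrac12(M(r)/2)^L\le Ce^{\varepsilon k}\norm T^{L-2}\norm f_2^2 .
\]
Inserting \eqref{eq:large} gives
\[
 \norm T^2\le2^{L+1}(n+1)^LCe^{2\varepsilon k}\norm f_2^2 .
\]
Since $L\le\max_jL_j$, which depends only on $\varepsilon$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:quotient}]
Let $Y\subset X$ be a maximal union of $Q$-orbits in which distinct orbits have distance at least $1$. It is coarsely dense in $X$, and it is uniformly locally finite by (a). Being a coarsely dense subset of a CAT(0) space, it is weakly geodesic and strongly bolic. The action of $Q$ on $Y$ is proper and isometric.

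Two results apply to such an action. By Kasparov and Skandalis \cite{KS}, the group $Q$ has a $\gamma$-element. By Lafforgue \cite{Laf02}, for every unconditional completion $\mathcal A(Q)$ of $\C Q$ the assembly map
\[
 K_*^Q(\underline EQ)\to K_*(\mathcal A(Q))
\]
is an isomorphism. We take the completion for the norm $\norm f_{\mathcal A}=\norm{\lambda_Q(\abs f)}$. It is a subalgebra of $C^*_rQ$, and $\mu_Q$ factors through its $K$-theory. It suffices to show that $K_0(\mathcal A(Q))\to K_0(C^*_rQ)$ is surjective. For then $\mu_Q$ is surjective, so $\gamma$ acts as the identity.

Let $p\in M_d(C^*_rQ)$ be a projection. Choose a self-adjoint $e\in M_d(\C Q)$ with $\norm{e-p}<1/10$, and put $b=e-e^2$. Then $\norm b<1/4$, and the spectral projection of $e$ for the interval $(1/2,\infty)$ is
\[
 p'=\tfrac12+\sum_{j\ge0}\binom{2j}{j}\bigl(e-\tfrac12\bigr)b^j .
\]
It is equivalent to $p$.

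Suppose that $e$ is supported in $\{\ell\le k\}$, with $k\ge1$. The entries of the $j$-th term of the series are supported in $\{\ell\le(2j+1)k\}$. Their $\ell^2$-norms are bounded by the operator norm of that term, which is at most $(4\norm b)^j$. Choose $\varepsilon>0$ with $4\norm b\,e^{2\varepsilon k}<1$. Lemma \ref{lem:decay} then shows that the series converges in $M_d(\mathcal A(Q))$. So $p'$ is an idempotent over $\mathcal A(Q)$, and $[p]$ lies in the image.
\end{proof}

This also completes the proof of Theorem \ref{thm:appl}.

\section{Final remarks}

Our results concern the trace, and we do not prove the Baum--Connes conjecture for the groups of Theorem \ref{thm:appl}. The argument shows that every class $x-\alpha^*\gamma\cdot x$ has trace zero. It does not show that the class itself vanishes.

We also fall short of the trace conjecture for all linear groups. Every finitely generated linear group is residually finite. So Theorem \ref{thm:main} reduces the problem to the trace formula for the image in the semisimple quotient. In Theorem \ref{thm:appl}(\ref{it:linear}) the remaining restriction is that this image has no unipotent elements.

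The basic case which is left out is $SL_n(\Z)$ for $n\ge3$. There the unipotent subgroups violate \eqref{eq:uniform}. They do not lie in an amenable normal subgroup, so Theorem \ref{thm:main} cannot remove them.

\end{document}
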